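\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amssymb,mathtools,fullpage,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\overline{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\co}{co}

\title[Shrinking a connected set to a point]{Shrinking a connected set to a point
using the flow by minimal curvature. A Grayson-type theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

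\begin{document}

\begin{abstract}
We describe how a non-convex set disappears when its boundary moves with speed
equal to the smallest principal curvature. We prove that, in every dimension,
a bounded connected domain with continuous boundary stays connected and shrinks
to a single point. No assumption is made on its curvature or on its topology.
For the mean curvature flow this holds in the plane, by Grayson's theorem, and
fails in all higher dimensions. We also obtain a non-collapsing estimate that
is valid through singularities. It implies that almost every smooth domain in
a parallel family shrinks at the rate of a ball without flattening, and that
every smooth strictly star-shaped domain becomes convex before it vanishes.
The proofs consist of explicit strategies for the Kohn--Serfaty game.
\end{abstract}

\maketitle

\begin{center}\begin{minipage}{13cm}\tableofcontents\end{minipage}\end{center}

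\section{Introduction}

\subsection{Description of the problem}

Our goal is to understand what the flow by minimal curvature does to a set that
is not convex. In the plane this flow is curve shortening, and Grayson's theorem
\cite{Gr1} says that every smooth Jordan curve becomes convex and contracts to a
point. For the mean curvature flow there is no such theorem in higher
dimensions: a dumbbell breaks into two pieces \cite{Gr2}, and a thin torus
collapses onto a circle.

Gonz\'alvez, Miranda, Rossi and Ruiz-Cases \cite{GMRR} showed that the flow by
minimal curvature keeps, in every dimension, a planar property that the mean
curvature flow loses: if it is stopped by an obstacle, it converges to the convex
hull of the obstacle (under a connectivity condition). They also observed that
without an obstacle the set vanishes in finite time. Here we show that the way in
which it vanishes is again the planar one. A connected domain never breaks, and
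it ends in a single point.

\subsubsection{The flow and its level set equation}
Let $N\geq2$ and let $\Omega_0\subset\RR^N$ be a nonempty bounded open set. Take
a continuous function $u_0$, constant outside a compact set, with
$\Omega_0=\{u_0>0\}$. Let $u$ be the viscosity solution of
\begin{equation}\label{PE}\tag{$P$}
\partial_tu=\sup_{\substack{|v|=1\\ v\perp\nabla u}}\langle D^2u\,v,v\rangle
\quad\text{in }\RR^N\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
The \emph{flow by minimal curvature} of $\Omega_0$ and its \emph{extinction time}
are
\[
\Omega_t=\Phi_t(\Omega_0):=\{x:u(x,t)>0\},\qquad
T:=\sup\{t:\Omega_t\neq\emptyset\}.
\]
They do not depend on the choice of $u_0$. Where $\partial\Omega_t$ is smooth, it
moves inwards with speed equal to its smallest principal curvature. In
particular, a saddle point moves outwards, so holes may close and distant parts
of $\Omega_t$ may collide.

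\subsubsection{The game behind the equation}
Fix $\eps>0$. In each round of the game of Kohn and Serfaty \cite{KS}, Paul picks
a unit vector $v$, Carol picks a sign, the position moves from $x$ to
$x\pm\eps v$, and the clock goes back by $\eps^2/2$. When the clock runs out,
Paul receives the value of $u_0$ at the final position. The value of the game is
determined by $u^\eps(\cdot,t)=u_0$ for $t\leq0$ and
\begin{equation}\label{DPP}\tag{$P_\eps$}
u^\eps(x,t)=\sup_{|v|=1}\min_{\pm}u^\eps\big(x\pm\eps v,t-\tfrac12\eps^2\big),
\qquad t>0,
\end{equation}
and $u^\eps\to u$ as $\eps\to0$. One round acts on superlevel sets through the map
\begin{equation}\label{defS}
S(U)=S_\eps(U):=\{x:\ x+\eps v\in U\text{ and }x-\eps v\in U
\text{ for some unit vector }v\}.
\end{equation}
Thus $S(U)$ consists of the midpoints of the chords of length $2\eps$ with both
ends in $U$. All our proofs rest on elementary properties of this map.

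\subsection{Statements of the results}

For an open set $\Omega$, a point $z$ and radii $0<r'<r$, let
$\NN(\Omega;z,r',r)$ be the number of connected components of
$\Omega\cap B_r(z)$ that meet $\cB_{r'}(z)$. The only regularity that our main
theorem requires is
\begin{equation}\label{F}\tag{F}
\NN(\Omega_0;z,r',r)<\infty\qquad\text{for all }z\in\RR^N\text{ and }0<r'<r.
\end{equation}
This holds if $\Omega_0$ is locally the subgraph of a continuous function, and in
particular for smooth and Lipschitz domains. Indeed, in that case every point of
the compact set $\overline{\Omega}_0\cap\cB_{r'}(z)$ has a neighbourhood inside
$B_r(z)$ that meets $\Omega_0$ in a connected set. It also holds for the open
$\delta$-neighbourhood of any bounded set, because then the components that we
count have volume bounded from below.

In Sections \ref{sect.conn} and \ref{sect.point} we prove our main result.

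\begin{theorem}[Extinction at a point]\label{thm.point}
Let $\Omega_0\subset\RR^N$, $N\geq2$, be a bounded connected open set that
satisfies \eqref{F}. Then $\Omega_t$ is connected for every $t\in[0,T)$, and
there is a point $x_*\in\RR^N$ such that
\[
\lim_{t\to T^-}\ \sup_{x\in\Omega_t}|x-x_*|=0 .
\]
\end{theorem}

To describe the shape of $\Omega_t$ near $x_*$ we need a non-collapsing estimate.
For a bounded open set $\Omega$ and $x\in\Omega$, put
\[
\PP_\Omega(x):=\sup\big\{\rho^2-|x-c|^2:\ B_\rho(c)\subset\Omega\big\}.
\]
Up to sign, $\rho^2-|x-c|^2$ is the power of $x$ with respect to the sphere
$\partial B_\rho(c)$. The comparison principle says that the distance from one
flow to the complement of a larger one does not decrease. In Section
\ref{sect.balls} we show that the same is true for the power.

\begin{theorem}[Non-collapsing]\label{thm.power}
Let $A_0\subset\Omega_0$ be arbitrary bounded open sets, with flows $A_t$ and
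$\Omega_t$, and let $P>0$. If $\PP_{\Omega_0}\geq P$ in $A_0$, then
\[
\PP_{\Omega_t}\geq P\quad\text{in }A_t\qquad\text{for every }t>0 .
\]
\end{theorem}

Concentric balls show that this estimate is sharp. Section \ref{sect.smooth}
contains two applications. For the first one, let $d_0$ be the signed distance to
$\partial\Omega_0$, positive inside. Denote by $\Omega^a_t$ the flow of the
parallel domain $\Omega_0^a=\{d_0>a\}$ and by $T(a)$ its extinction time.

\begin{theorem}[Generic rate of extinction]\label{thm.generic}
Let $\Omega_0$ be a bounded connected domain of class $C^{1,1}$. For almost every
$a$ in a neighbourhood of $0$ there are constants $c,C>0$ such that, for all
$t<T(a)$ close to $T(a)$,
\[
\Omega^a_t\ \text{ contains a ball of radius }\ c\sqrt{T(a)-t}
\qquad\text{and}\qquad \diam\Omega_t^a\leq C\sqrt{T(a)-t}.
\]
More precisely, this holds at every $a$ in that neighbourhood for which
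\begin{equation}\label{Lip}
\limsup_{b\to a}\frac{|T(b)-T(a)|}{|b-a|}<\infty .
\end{equation}
\end{theorem}

The second application gives the convexity statement of Grayson's theorem for
star-shaped domains, at an explicit time.

\begin{theorem}[Star-shaped domains become convex]\label{thm.star}
Let $\Omega_0\subset B_R(0)$ be a domain of class $C^{1,1}$ that is star-shaped
with respect to every point of $B_r(0)$. Take $r$ so small that $\Omega_0$ has an
interior tangent ball of radius $r$ at every boundary point. Then
\[
\Omega_t\ \text{ is convex for }\quad T-\frac{r^4}{32R^2}\leq t<T .
\]
Moreover, there are $c,C>0$ such that
$B_{c\sqrt{T-t}}(x_*)\subset\Omega_t\subset B_{C\sqrt{T-t}}(x_*)$ for all $t<T$
close to $T$.
\end{theorem}

\subsection{Two explicit solutions}\label{sect.examples}

Let $N\geq3$. The following examples show that, under the hypotheses of Theorem
\ref{thm.point}, the set need not become round and need not become convex. In
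both of them a function $w$ satisfies the identity in \eqref{DPP}: for every $v$,
one of the two signs does not increase $w$, while a vector $v$ orthogonal to $x$
and to $e_N$ leaves $w$ unchanged. Hence $\max\{w,-1\}$ solves \eqref{PE}. In both
cases $T=1/2$.

The first example is $w=1-2t-|x|^2-\beta x_N^2$ with $\beta\geq0$. It shows that
these oblate ellipsoids shrink without changing their shape.

The second one is $w=\min\{1-2t-|x|^2-2x_N,\ 20x_N-1+2t+|x|^2\}$. It gives the
meniscus
\[
\Omega_t=\big\{x:\ 2x_N<1-2t-|x|^2<20x_N\big\}.
\]
For small $h>0$, the section of $\Omega_t$ by $\{x_N=h\}$ is an annulus, so
$\Omega_t$ is never convex. It also flattens, since it lies in the slab
$\{0<x_N<T-t\}$. Yet $\Omega_0$ is a Lipschitz domain, star-shaped with respect to
all points near $z=e_N/4$. To check this, note that $\Omega_0$ is a ball containing
$z$ from which a ball centred at $-10e_N$ has been removed, and that
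$(z-y)\cdot(y+10e_N)\geq3/2$ at every point $y$ of the concave face. Therefore
$C^{1,1}$ cannot be replaced by Lipschitz in Theorem \ref{thm.star}.

\subsection{Comments on the proofs and on the hypotheses}

The flow has no smoothing effect, as the meniscus shows, and we have no analogue
of the area and entropy formulas on which the usual proofs of Grayson's theorem
rely. We use three properties of the map $S$ instead.

The first one is topological. If a chord of length $2\eps$ slides along a path,
its midpoint traces a connected set. This prevents splitting, and it shows that
the number of components of $\Omega_t$ inside a shrinking ball cannot increase.
In particular, \eqref{F} survives all singularities.

The second one says that Paul can imitate a given strategy from a nearby position,
keeping a distance that varies in space. Thus a path that is thick only in its
middle part stays thick there, however thin its ends are. If two different points
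survived until time $T$, condition \eqref{F} would give us paths to both of them
that share a fixed thick middle part. That part would outlive $T$.

The third one says that, if the two positions offered to Carol lie in winning
balls, then so does the current position. The new ball is obtained either by
shrinking one of the two balls or by averaging them, and this gives Theorem
\ref{thm.power}. At distance $\delta$ from a smooth boundary the power is of
order $\delta$, whereas the square of the distance is only $\delta^2$. This gain
is what Theorems \ref{thm.generic} and \ref{thm.star} use.

We do not prove that every connected $C^{1,1}$ domain becomes convex before it
vanishes. That question remains open, as does the necessity of \eqref{F} in
Theorem \ref{thm.point}.

\subsection{Precedents}

Our starting point is \cite{GMRR}, which extends to every dimension the planar
results of Misu \cite{Misu} on the obstacle problem. From \cite{GMRR} we take the
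well-posedness of \eqref{PE} and the convergence of the game. The level set method
was made rigorous in \cite{CGG,ES}. The function $-u$ solves the equation of
Ambrosio and Soner \cite{AS} for curves in $\RR^N$. Their flow of a closed curve,
knotted or not, is the intersection of the flows of its $\delta$-neighbourhoods,
and Theorem \ref{thm.point} applies to each of these neighbourhoods. Larsson and
Ruf \cite{LR} related the flow by minimal curvature to exit times of martingales,
and they proved that convex bodies stay convex.

Contraction of \emph{convex} hypersurfaces to a point is classical
\cite{GH,Hu,An1}, although for some speeds a convex body collapses to a segment or
a disc \cite{AMZ}. Beyond the convex case and the plane, contraction to a point
is known for special classes of initial data. See \cite{MP} for hypersurfaces
moving by mean curvature and \cite{Sun} for space curves with a convex projection.
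We are not aware of earlier results on the shape at extinction of non-convex sets
under the flow by minimal curvature when $N\geq3$.

Several of our tools have counterparts for other flows. Proposition
\ref{prop.count} is in the spirit of the intersection counting of Angenent
\cite{Ang} and the topological monotonicity of White \cite{Wh}. Lemma
\ref{lem.shadow} plays the role of Ilmanen's localized avoidance principle, see
\cite[Appendix C]{CCMS}. Non-collapsing estimates for smooth flows are due to
Sheng and Wang \cite{SW} and Andrews \cite{An2}. For concave speeds, Andrews,
Langford and McCoy \cite{ALM} showed that the curvature of the largest interior
tangent ball is a subsolution of the linearized flow. Theorem \ref{thm.power} can
be read as a finite difference form of that statement which needs no regularity.
Dilations were used for star-shaped mean curvature flow by Smoczyk \cite{Sm}, and
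they were combined with non-collapsing by Lin \cite{Lin}. One-sided perturbations
are used to obtain generic behaviour in \cite{CCMS}. Finally, for other
applications of games to convexity and to extinction times we refer to
\cite{LSZ,ST,GK}.

\section{From the game to the flow}\label{sect.game}

The following is the only result on viscosity solutions that we use.

\begin{theorem}[{\cite[Theorems 1.1--1.3]{GMRR}}; see \cite{KS} for $N=2$]
\label{thm.conv}
Let $u_0$ be continuous and constant outside a compact set. Then \eqref{PE} has a
unique bounded viscosity solution $u$. It is continuous, and $u^\eps\to u$ locally
uniformly in $\RR^N\times[0,\infty)$ as $\eps\to0$.
\end{theorem}

The results in \cite{GMRR} are stated with an obstacle. To obtain Theorem
\ref{thm.conv} one subtracts a constant, so that $u_0$ is negative at infinity,
and takes as obstacle, for both the equation and the game, a constant below
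$\min u_0$.

Whenever a time $t>0$ is fixed, we play with $n$ rounds and we write
\[
\eps=\sqrt{2t/n},\qquad t_k=k\eps^2/2\quad(0\leq k\leq n),\qquad S=S_\eps .
\]
We denote by $S^k$ the $k$-th iterate of $S$, and for $a>0$ we put
\[
F_a:=\{x:\dist(x,\RR^N\setminus\Omega_0)>a\}.
\]
The map $S$ is monotone, it commutes with rigid motions and it sends open sets to
open sets. Also $S(U)\subset\co(U)$, and
\begin{equation}\label{Sball}
S\big(B_\rho(c)\big)=\{x:|x-c|^2<\rho^2-\eps^2\}.
\end{equation}
In \eqref{Sball}, one inclusion is the parallelogram law, and for the other one
Paul takes $v\perp x-c$.

\begin{lemma}\label{lem.dict}
Fix $t>0$.
\begin{enumerate}[\rm i)]
\item If $x\in\Omega_t$, there is $a>0$ such that $x\in S^n(F_a)$ for all large $n$.
\item For every $a>0$ we have $S^n(F_a)\subset\Omega_t$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{DPP}, $\{u^\eps(\cdot,t)>\alpha\}=S^n(\{u_0>\alpha\})$. Every set
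$\{u_0>\alpha\}$ with $\alpha>0$ lies in some $F_a$, and every $F_a$ lies in some
$\{u_0>\alpha\}$ with $\alpha>0$. Both claims now follow from the uniform
convergence of $u^\eps(\cdot,t)$ on the bounded set $\co(\Omega_0)$.
\end{proof}

Lemma \ref{lem.dict} characterizes $\Omega_t$ in terms of $\Omega_0$ alone. It
shows that $\Phi_t$ is monotone, that it commutes with rigid motions, and that
\begin{equation}\label{basic}
\Phi_{\lambda^2t}(\lambda\Omega)=\lambda\Phi_t(\Omega),\qquad
\Phi_t(\Omega)\subset\co(\Omega),\qquad
\Phi_t(B_\rho(c))=\{x:|x-c|^2<\rho^2-2t\}.
\end{equation}
If we take $u_0=\dist(\cdot,\RR^N\setminus\Omega_0)$, then $u(\cdot,s)$ vanishes
outside $\co(\Omega_0)$, and uniqueness gives $\Phi_{t+s}=\Phi_t\circ\Phi_s$. It
follows that $0<T<\infty$, that $\Omega_t\neq\emptyset$ exactly when $t<T$, and
that
\begin{equation}\label{inradius}
B_\rho(c)\subset\Omega_t\quad\Longrightarrow\quad\rho^2\leq2(T-t).
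\end{equation}

Next we follow a point of $\Omega_t$ backwards in time, with Carol pulling towards
a given centre.

\begin{lemma}\label{lem.traj}
Let $t>0$, $x\in\Omega_t$ and $z\in\RR^N$. There is $a>0$ such that, for all large
$n$, there are points $p_0,\dots,p_n=x$ with $|p_{k+1}-p_k|=\eps$ and
\[
|p_k-z|^2\leq|x-z|^2+2(t-t_k),\qquad
\cB_{2b}(p_k)\subset S^k(F_b)\quad\text{for all }0<b\leq a .
\]
Along a subsequence of values of $n$, the point $p_0$ converges to a point of
$\Omega_0$.
\end{lemma}

\begin{proof}
Choose $a$ with $x\in S^n(F_{3a})$ for all large $n$. Given
$p_{k+1}\in S^{k+1}(F_{3a})$, there is a unit vector $v$ with
$p_{k+1}\pm\eps v\in S^k(F_{3a})$. One of these two points, which we call $p_k$,
satisfies $|p_k-z|^2\leq|p_{k+1}-z|^2+\eps^2$. The inclusion of balls holds because
$F_{3a}+\cB_{2b}(0)\subset F_b$ and $S$ commutes with translations. Finally,
$p_0\in F_{3a}$, and this set has compact closure in $\Omega_0$.
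\end{proof}

\section{Connected sets remain connected}\label{sect.conn}

We begin with the sliding chord argument.

\begin{lemma}\label{lem.chain}
Let $O_0,\dots,O_n$ be open sets with $S(O_k)\subset O_{k+1}$. Let $p_k,q_k$ be
points such that, for all $k$,
\[
|p_{k+1}-p_k|\leq\eps,\qquad|q_{k+1}-q_k|\leq\eps,\qquad
\cB_{2\eps}(p_k)\cup\cB_{2\eps}(q_k)\subset O_k .
\]
If $p_0$ and $q_0$ lie in the same component of $O_0$, then $p_n$ and $q_n$ lie in
the same component of $O_n$.
\end{lemma}

\begin{proof}
We argue by induction. Let $\gamma:[0,1]\to O_k$ be a path from $p_k$ to $q_k$, let
$U$ be the component of $O_{k+1}$ that contains $p_{k+1}$, and suppose that
$q_{k+1}\notin U$. Then $U$ contains $\cB_\eps(p_k)$ and is disjoint from
$\cB_\eps(q_k)$. In particular $|p_k-q_k|>2\eps$. For $(\lambda,s)\in[0,1]^2$ put
\[
\alpha=\gamma\big(\lambda(1-s)\big),\qquad\beta=\gamma\big(\lambda(1-s)+s\big),
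\qquad g=|\alpha-\beta|-2\eps,\qquad\mu=\frac{\alpha+\beta}2 .
\]
We have $g<0$ on $\{s=0\}$ and $g>0$ on $\{s=1\}$. On the compact set $Z=\{g=0\}$,
the midpoint $\mu$ belongs to $S(O_k)\subset O_{k+1}$. Hence $Z_0=Z\cap\{\mu\in U\}$
and $Z_1=Z\setminus Z_0$ are both open and closed in $Z$.

On $Z\cap\{\lambda=0\}$ we have $\alpha=p_k$, so $\mu\in U$. On
$Z\cap\{\lambda=1\}$ we have $\beta=q_k$, so $\mu\notin U$. Therefore
$E_0=Z_0\cup\{\lambda=0\}$ and $E_1=Z_1\cup\{\lambda=1\}$ are disjoint closed sets.
The function $h=\dist(\cdot,E_0)-\dist(\cdot,E_1)$ is negative on $E_0$ and
positive on $E_1$. By the Poincar\'e--Miranda theorem, $g$ and $h$ have a common
zero in the square. This is impossible, because $Z\subset E_0\cup E_1$.
\end{proof}

\begin{proposition}\label{prop.count}
For every bounded open set $\Omega_0$ and all $t>0$, $z\in\RR^N$ and $0<r'<r$,
\[
\NN(\Omega_t;z,r',r)\leq\NN\big(\Omega_0;z,\sqrt{r'^2+2t},\sqrt{r^2+2t}\big).
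\]
In particular, the flow preserves condition \eqref{F}, and it preserves
connectedness.
\end{proposition}

\begin{proof}
Put $r_k=(r^2+2(t-t_k))^{1/2}$ and $r_k'=(r'^2+2(t-t_k))^{1/2}$. Note that $r_0$
and $r_0'$ do not depend on $n$. Let $x^1,\dots,x^m\in\cB_{r'}(z)$ lie in different
components of $\Omega_t\cap B_r(z)$. Apply Lemma \ref{lem.traj} to each $x^i$, with
centre $z$ and a common value of $a$. We obtain points $p^i_k\in\cB_{r_k'}(z)$, and
along a common subsequence $p_0^i\to\bar p^{\,i}\in\Omega_0\cap\cB_{r_0'}(z)$. It is
enough to show that the points $\bar p^{\,i}$ lie in different components of
$\Omega_0\cap B_{r_0}(z)$.

Suppose that $\bar p^{\,i}$ and $\bar p^{\,j}$, with $i\neq j$, are joined by a path
in this set. The path lies in $F_b$ for some $0<b\leq a$. Let
\[
O_k=S^k(F_b)\cap B_{r_k}(z).
\]
By \eqref{Sball}, $S(O_k)\subset O_{k+1}$. For large $n$ in the subsequence, $p_0^i$
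and $p_0^j$ lie in the same component of the open set $O_0$. Also, since
$r_k-r_k'\geq(r^2-r'^2)/(2r_0)$, the closed balls of radius $2\eps$ centred at
$p^i_k$ and $p^j_k$ lie in $O_k$. By Lemma \ref{lem.chain}, $x^i$ and $x^j$ lie in
the same component of $O_n$. But $O_n\subset\Omega_t\cap B_r(z)$ for large $n$, by
Lemma \ref{lem.dict}, and we have a contradiction.

For the claim on connectedness, take $r'$ so large that
$\co(\Omega_0)\subset B_{r'}(z)$.
\end{proof}

\section{Thick paths and the extinction at a single point}\label{sect.point}

\subsection{Imitating a strategy at a variable distance}
For a unit vector $v$ we write $f_v=\nabla f\cdot v$ and
$f_{vv}=\langle D^2f\,v,v\rangle$, where the derivatives are taken in space.

\begin{definition}
A positive function $f\in C^2(\RR^N\times[0,t])$ is an \emph{admissible radius} if,
at every point and for every unit vector $v$,
\begin{equation}\label{adm}
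|\nabla f|<1\qquad\text{and}\qquad\partial_tf<f_{vv}-\frac{f_v^4}{f}.
\end{equation}
We then write $E(z,s)$ for the closed ball with centre $z$ and radius $f(z,s)$.
\end{definition}

\begin{lemma}\label{lem.shadow}
Let $f$ be an admissible radius and let $Z\subset\RR^N$ be compact. If $\eps$ is
small enough, then
\[
E\big(z,s+\tfrac12\eps^2\big)\subset S\big(E(z+\eps v,s)\cup E(z-\eps v,s)\big)
\]
for all $z\in Z$, all unit vectors $v$ and all $s\in[0,t-\eps^2/2]$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence $\eps\to0$, with corresponding $z,v,s$, and with points
$w$ that lie in the left-hand side but not in the right-hand side. We may assume that
all of them converge. In what follows, $f$ and its derivatives are evaluated at
$(z,s+\eps^2/2)$. Put
\[
\xi=w-z,\qquad m=\xi\cdot v+ff_v ,
\]
so that $|\xi|\leq f$. For a unit vector $\omega$ and signs $\sigma,\sigma'$,
Taylor's formula gives
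\begin{equation}\label{taylor}
\begin{aligned}
&|w+\sigma'\eps\omega-(z+\sigma\eps v)|^2-f(z+\sigma\eps v,s)^2\\
&\qquad=|\xi|^2-f^2+2\eps(\sigma'\xi\cdot\omega-\sigma m)
+\eps^2\big(|\sigma'\omega-\sigma v|^2-f_v^2-ff_{vv}+f\partial_tf\big)+o(\eps^2).
\end{aligned}
\end{equation}
We reach a contradiction if we find $\omega$ such that, for each $\sigma'$, this
expression is negative for some $\sigma$.

If $\lim(|\xi|-f)<0$ or $\lim m\neq0$, we take $\omega\perp\xi$ and we choose
$\sigma$ with $\sigma m=|m|$. Then \eqref{taylor} is negative for both values of
$\sigma'$ when $\eps$ is small.

In the remaining case $|\xi|-f\to0$ and $m\to0$. Let $q=\lim f_v^2<1$, and let
$v^\perp$ be the component of $v$ orthogonal to $\xi$. Since $m\to0$, we have
$(v\cdot\xi)^2/|\xi|^2\to q$, and therefore $|v^\perp|\to\sqrt{1-q}>0$. Take
\[
\omega=\frac{m}{|\xi|^2}\,\xi+\sqrt{1-\frac{m^2}{|\xi|^2}}\ \frac{v^\perp}{|v^\perp|},
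\qquad\sigma=\sigma' .
\]
The term of order $\eps$ in \eqref{taylor} vanishes, and
\[
|\omega-v|^2-f_v^2\longrightarrow2-2\sqrt{1-q}-q=\big(1-\sqrt{1-q}\big)^2\leq q^2 .
\]
By \eqref{adm}, the coefficient of $\eps^2$ has a negative limit. As $|\xi|\leq f$,
the expression \eqref{taylor} is negative for small $\eps$.
\end{proof}

\begin{corollary}\label{cor.thick}
Let $f$ be an admissible radius on $\RR^N\times[0,t]$ and let $b>0$. The sets
\[
O_k=\{z:\ E(z,t_k)\subset S^k(F_b)\},\qquad0\leq k\leq n,
\]
are open. For all large $n$ they satisfy $S(O_k)\subset O_{k+1}$, and
$E(z,t)\subset\Omega_t$ for every $z\in O_n$.
\end{corollary}

\begin{proof}
They are open because $S^k(F_b)$ is open and $f$ is continuous. The rest follows from
Lemma \ref{lem.shadow}, with $Z$ the closure of $\co(\Omega_0)$, and from Lemma
\ref{lem.dict}.
\end{proof}

The next radius can be made arbitrarily small outside a slab, and its rate of decay
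does not depend on how small it is there.

\begin{lemma}\label{lem.bump}
Let $g(y)=(1-y^2)_+^3$. For all $b>0$ and $0<\delta\leq1/36$, the function
\[
f(z,s)=e^{-12s}\big(b+\delta g(z_1)\big)
\]
is an admissible radius on every interval $[0,t]$.
\end{lemma}

\begin{proof}
We have $g\in C^2(\RR)$, $|g'|\leq6$ and $(g')^4\leq6^4g^2$. For $|y|<1$ we have
$g''=6(1-y^2)(5y^2-1)$. This is negative only if $y^2<1/5$, and hence $g''\geq-10g$.
Therefore $|\nabla f|\leq1/6$, $f_{vv}\geq-10f$ and
\[
f_v^4\leq6^4\delta^2\big(e^{-12s}\delta g\big)^2\leq f^2 .
\]
It follows that $f_{vv}-f_v^4/f\geq-11f>\partial_tf$.
\end{proof}

\subsection{The set shrinks to a point}

\begin{proof}[Proof of Theorem \ref{thm.point}]
The sets $\Omega_t$ are connected by Proposition \ref{prop.count}. By \eqref{basic},
their closed convex hulls form a decreasing family of nonempty compact sets for $t<T$.
So it is enough to prove that $\diam\Omega_t\to0$ as $t\to T^-$.

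Suppose not. Then there are times $\tau_j\uparrow T$ and points
$x^j,y^j\in\Omega_{\tau_j}$ that converge to two different points $x$ and $y$. After a
rigid motion and a dilation, and discarding finitely many $j$, we may assume that
\[
x=-2e_1,\qquad y=2e_1,\qquad|x^j-x|<\tfrac14,\qquad|y^j-y|<\tfrac14 .
\]
By Proposition \ref{prop.count}, every $\Omega_s$ with $s<T$ satisfies the hypotheses
of the theorem. Restarting the flow at a time close to $T$, we may also assume that
$0<\tau_j<T<1/32$.

\textsc{Step 1. Paths with a common middle part.}
For each $j$ we apply Lemma \ref{lem.traj}, with $t=\tau_j$, to the point $x^j$ with
centre $x^j$ and to the point $y^j$ with centre $y^j$. We obtain $a_j>0$ and, for all
large $n$, points
\[
p^j_k\in\cB_{1/2}(x),\qquad q^j_k\in\cB_{1/2}(y),\qquad0\leq k\leq n,
\]
with $p^j_n=x^j$ and $q^j_n=y^j$. Along a subsequence of values of $n$, which depends
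on $j$, we have $p_0^j\to\bar p^{\,j}\in\Omega_0\cap\cB_{1/2}(x)$ and
$q_0^j\to\bar q^{\,j}\in\Omega_0\cap\cB_{1/2}(y)$.

By \eqref{F}, after passing to a subsequence in $j$ and relabelling, all the points
$\bar p^{\,j}$ lie in one component of $\Omega_0\cap B_1(x)$, and all the points
$\bar q^{\,j}$ lie in one component of $\Omega_0\cap B_1(y)$. Since $\Omega_0$ is
connected, there is a path $\Gamma\subset\Omega_0$ from $\bar p^{\,1}$ to
$\bar q^{\,1}$. Fix $0<\delta\leq1/36$ such that $\Gamma\subset F_{3\delta}$. For each
$j$ we get a path $\gamma_j\subset\Omega_0$ from $\bar p^{\,j}$ to $\bar q^{\,j}$ by
attaching to $\Gamma$ one path in $\Omega_0\cap B_1(x)$ and one in
$\Omega_0\cap B_1(y)$. The attached pieces lie in $\{|z_1|>1\}$, and $\delta$ does not
depend on $j$.

\textsc{Step 2. The middle part stays thick.}
Fix $j$ and choose $0<b\leq\min\{a_j,\delta\}$ with $\gamma_j\subset F_{2b}$. Let $f$
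be the radius of Lemma \ref{lem.bump}, and let $O_k$ be the sets of Corollary
\ref{cor.thick} with $t=\tau_j$. We have $f(\cdot,0)\leq2\delta$ on $\Gamma$, and
$f(\cdot,0)=b$ on the attached pieces. Hence $\gamma_j\subset O_0$. The set $O_0$ is
open and does not depend on $n$, so $p^j_0$ and $q^j_0$ lie in the same component of
$O_0$ for large $n$ in the subsequence.

Let $2\eps\leq b$ and $z\in\cB_{2\eps}(p^j_k)$. Then $|z_1|>1$, so that
$f(z,t_k)\leq b$ and
\[
E(z,t_k)\subset\cB_{2b}(p^j_k)\subset S^k(F_b).
\]
Thus $\cB_{2\eps}(p^j_k)\subset O_k$, and in the same way
$\cB_{2\eps}(q^j_k)\subset O_k$. By Lemma \ref{lem.chain}, for such large $n$ there is
a path in $O_n$ from $x^j$ to $y^j$. It contains a point $z$ with $z_1=0$. By
Corollary \ref{cor.thick}, $\Omega_{\tau_j}$ contains the ball $E(z,\tau_j)$, whose
radius is at least $\delta e^{-12T}$. Now \eqref{inradius} gives
\[
\delta^2e^{-24T}\leq2(T-\tau_j)\qquad\text{for every }j,
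\]
which contradicts $\tau_j\to T$.
\end{proof}

\section{Averaging balls and the non-collapsing estimate}\label{sect.balls}

To prove Theorem \ref{thm.power} we attach a ball to each position of the game.
Averaging two balls with distant centres loses some power. To pay for this loss we add
to the power a small strictly convex function of the centre. Given $\eta>0$, we write
\[
D(x,c,p):=\big\{w:\ |w-c|^2<|x-c|^2+p+\eta|c|^2\big\}.
\]

\begin{lemma}\label{lem.balls}
Let $P_0,R,\eta>0$ and $M=32R^2/P_0$. There is $\eps_0>0$ with the following property.
If $\eps<\eps_0$, $p\geq P_0$, $x\in\RR^N$, $|v|=1$ and $c_+,c_-\in B_R(0)$, then there
is $c'\in\{c_+,c_-,\frac12(c_++c_-)\}$ such that
\[
D(x,c',p-M\eta\eps^2)\subset S\big(D(x+\eps v,c_+,p)\cup D(x-\eps v,c_-,p)\big).
\]
\end{lemma}

\begin{proof}
Let $D_\pm=D(x\pm\eps v,c_\pm,p)$, let $\rho_\pm$ be the radius of $D_\pm$, and let
$Q_\pm(w)=\rho_\pm^2-|w-c_\pm|^2$. Put
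\[
c=\frac{c_++c_-}2,\qquad d=\frac{c_+-c_-}2,\qquad\xi=x-c .
\]

\textsc{Case $|\xi\cdot v|\geq d\cdot v$.} We have
\[
\rho_\pm^2-\eps^2=|x-c_\pm|^2+p+\eta|c_\pm|^2+2\eps(\pm\xi\cdot v-d\cdot v).
\]
For one of the two signs the last term is nonnegative. For that sign, \eqref{Sball}
gives $D(x,c_\pm,p)\subset S(D_\pm)$, and we take $c'=c_\pm$.

\textsc{Case $|\xi\cdot v|<d\cdot v$.} We take $c'=c$. Let
$w\in D(x,c,p-M\eta\eps^2)$, and put $\zeta=w-c$ and
\[
\sigma=|\xi|^2+p+\eta|c|^2-|\zeta|^2,\qquad
m=(\zeta-\xi+\eta c)\cdot d+\eps\,\xi\cdot v .
\]
Then $\sigma>M\eta\eps^2$. Expanding the squares we find, for every unit vector $\omega$,
\begin{align}
Q_\pm(w)-\eps^2&=\sigma+\eta|d|^2-2\eps\,d\cdot v\pm2m,\label{Q1}\\
Q_\pm(w\pm\eps\omega)&=\sigma+\eta|d|^2+2\eps\,d\cdot(\omega-v)
\pm2(m-\eps\,\zeta\cdot\omega).\label{Q2}
\end{align}
If \eqref{Q1} is positive for one sign, then $w\in S(D_\pm)$ for that sign and we are
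done. Otherwise $\sigma+\eta|d|^2+2|m|\leq2\eps|d|$, and hence
\begin{equation}\label{small}
|d|\leq2\eps/\eta,\qquad|m|\leq\eps|d|,\qquad\sigma\leq4\eps^2/\eta .
\end{equation}
From now on, $\eps$ is small in terms of $P_0$, $R$ and $\eta$ only. By \eqref{small},
\begin{equation}\label{zeta}
|\zeta|^2\geq|\xi|^2+P_0/2 .
\end{equation}

Let $d'$ be the component of $d$ orthogonal to $v$, and let $d''$ be the component of
$d$ orthogonal to $\zeta$. Since $|\xi\cdot v|\leq|d|$, we have
$|\xi\cdot d|\leq|d|^2+|\xi||d'|$. The definition of $m$ and \eqref{small} then give
\[
|\zeta\cdot d|\leq|\xi||d'|+\big(|d|+\eta R+2\eps\big)|d|\leq|\xi||d'|+2\eta R|d| .
\]
Put $\gamma=\eta R\sqrt{8/P_0}$. By the Cauchy--Schwarz inequality and \eqref{zeta},
\[
(\zeta\cdot d)^2\leq\big(|\xi|^2+P_0/2\big)\big(|d'|^2+\gamma^2|d|^2\big)
\leq|\zeta|^2\big(|d'|^2+\gamma^2|d|^2\big).
\]
Therefore $|d''|^2\geq(d\cdot v)^2-\gamma^2|d|^2$, and so $|d''|\geq d\cdot v-\gamma|d|$.

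Let $\theta=m/(\eps|\zeta|)$. By \eqref{small} and \eqref{zeta} we have
$|\theta|\leq\min\{1,\gamma/2\}$ for small $\eps$. Choose a unit vector $e\perp\zeta$
with $d\cdot e=|d''|$, and let
\[
\omega=\theta\frac{\zeta}{|\zeta|}+\sqrt{1-\theta^2}\,e .
\]
Then $\eps\,\zeta\cdot\omega=m$ and
$d\cdot\omega\geq|d''|-2|\theta||d|\geq d\cdot v-2\gamma|d|$. From \eqref{Q2} we obtain,
for both signs,
\[
Q_\pm(w\pm\eps\omega)\geq\sigma+\eta|d|^2-4\eps\gamma|d|
\geq\sigma-\frac{4\gamma^2\eps^2}{\eta}=\sigma-M\eta\eps^2>0 .
\]
Thus $w+\eps\omega\in D_+$ and $w-\eps\omega\in D_-$, that is, $w\in S(D_+\cup D_-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.power}]
Fix $t>0$ and $0<\kappa<P/8$, and take $R$ with $\Omega_0\subset B_R(0)$. We use Lemma
\ref{lem.balls} with $P_0=P/2$ and with $\eta$ so small that $\eta R^2\leq\kappa$ and
$2M\eta t\leq\kappa$. Put $a=\kappa/(2R)$ and
\[
\pi_k=P-3\kappa-kM\eta\eps^2,\qquad0\leq k\leq n .
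\]
Since $n\eps^2=2t$, we have $\pi_k\geq P-4\kappa\geq P_0$. We claim that, for large $n$
and all $k\leq n$,
\begin{equation}\label{induction}
\text{for every }x\in S^k(A_0)\text{ there is }c\in B_R(0)\text{ with }
D(x,c,\pi_k)\subset S^k(F_a).
\end{equation}

Let $x\in A_0$. There is a ball $B_\rho(c)\subset\Omega_0$ with
$\rho^2>|x-c|^2+P-\kappa$. The square of the radius of $D(x,c,\pi_0)$ is smaller than
$\rho^2-\kappa$. As $\rho\leq R$, that radius is smaller than $\rho-a$. This proves
\eqref{induction} for $k=0$. Lemma \ref{lem.balls} and the monotonicity of $S$ give the
step from $k$ to $k+1$.

Now let $x\in A_t$. By Lemma \ref{lem.dict}, for large $n$ we have $x\in S^n(A_0)$ and
$S^n(F_a)\subset\Omega_t$. Then \eqref{induction} gives
$\PP_{\Omega_t}(x)\geq\pi_n\geq P-4\kappa$. We conclude by letting $\kappa\to0$.
\end{proof}

\section{Behaviour of smooth domains near the extinction time}\label{sect.smooth}

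We use Theorem \ref{thm.power} together with two comparisons between power and distance.
First, if a $C^1$ domain $\Omega_0$ has an interior tangent ball of radius $r$ at every
boundary point, then
\begin{equation}\label{lower}
\PP_{\Omega_0}(x)\geq r\,\dist(x,\RR^N\setminus\Omega_0)\qquad\text{for }x\in\Omega_0 .
\end{equation}
Indeed, let $\delta$ be this distance. If $\delta\geq r$, we use the ball $B_\delta(x)$.
If $\delta<r$, we use the tangent ball at a nearest boundary point, which gives
$r^2-(r-\delta)^2\geq r\delta$. Second, for $x\in B_\rho(c)$ we have
$\rho^2-|x-c|^2\leq2\rho(\rho-|x-c|)$. By \eqref{inradius}, it follows that for any flow
\begin{equation}\label{upper}
\PP_{\Omega_t}(x)\leq\sqrt{8(T-t)}\ \dist(x,\RR^N\setminus\Omega_t)
\qquad\text{for }x\in\Omega_t .
\end{equation}

\subsection{Almost every parallel domain shrinks at the rate of a ball}

We first show that a long tube lives for a long time, however it is curled.

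\begin{lemma}\label{lem.tube}
Let $\rho>0$ and let $m\geq1$ be an integer. Suppose that a bounded open set $\Omega$
contains the closed balls of radius $\rho$ centred at the points of a path, and that the
ends of the path are at distance at least $8m^{3/2}\rho$ from each other. Then
$\Phi_{m\rho^2/32}(\Omega)\neq\emptyset$.
\end{lemma}

\begin{proof}
We say that a set \emph{contains a $(\varrho,\ell)$-tube} if it contains the closed balls
of radius $\varrho$ centred on some path from $\{z_1=-\ell\}$ to $\{z_1=\ell\}$. After a
dilation and a rigid motion, $\rho=1$ and $\Omega$ contains a $(1,\ell)$-tube with
$\ell\geq4m^{3/2}$. Put $K=2\sqrt m$ and $\Lambda=10/K^2$. We prove the following claim:
if $1/2\leq\varrho\leq1$, $\ell>K+1$ and a bounded open set $\Omega_0$ contains a
$(\varrho,\ell)$-tube, then $\Omega_{1/32}$ contains a
$(\varrho e^{-\Lambda/32},\ell-K-1)$-tube. The lemma follows by applying the claim $m$
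times, since $e^{-m\Lambda/32}>1/2$ and $m(K+1)<4m^{3/2}$.

Take a $C^2$ function $\chi:\RR\to[1/2,1]$ with $\chi(y)=1$ for $|y|\leq\ell-K-1$,
$\chi(y)=1/2$ for $|y|\geq\ell-1$, $|\chi'|\leq1/K$ and $|\chi''|\leq4/K^2$. Let
\[
f(z,s)=\varrho e^{-\Lambda s}\chi(z_1).
\]
Then $|f_v|\leq\min\{1/2,2f/K\}$ and $f_{vv}\geq-8f/K^2$. Hence
$f_{vv}-f_v^4/f\geq-9f/K^2>\partial_tf$, and $f$ is an admissible radius.

The given tube is compact, so it lies in $F_b$ for some $b>0$. Let $O_k$ be the sets of
Corollary \ref{cor.thick} with $t=1/32$. The given path lies in $O_0$. Let $p$ be one of
its ends and let $z\in\cB_{2\eps}(p)$. Since $\varrho^2-2t_k\geq3\varrho^2/4$, for small
$\eps$ we obtain from \eqref{Sball} that
\[
E(z,t_k)\subset\cB_{\varrho/2+2\eps}(p)\subset S^k(B_\varrho(p))\subset S^k(F_b).
\]
Thus Lemma \ref{lem.chain} applies with both ends kept fixed, and for large $n$ the ends
are joined by a path in $O_n$. A piece of this path crosses the slab
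$\{|z_1|\leq\ell-K-1\}$, where $f(\cdot,1/32)=\varrho e^{-\Lambda/32}$. By Corollary
\ref{cor.thick}, this piece gives the required tube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.generic}]
Choose $r>0$ such that $\partial\Omega_0$ has interior and exterior tangent balls of
radius $2r$ at every point. For $|a|<r$, the set $\Omega_0^a$ is a connected $C^{1,1}$
domain with interior tangent balls of radius $r$. If $-r<b<a<r$, the points of
$\Omega_0^a$ are at distance at least $a-b$ from the complement of $\Omega_0^b$. By
\eqref{lower} and Theorem \ref{thm.power},
\begin{equation}\label{levels}
\PP_{\Omega_t^b}\geq r(a-b)\quad\text{in }\Omega_t^a\qquad\text{for all }t\geq0 .
\end{equation}

The function $T(\cdot)$ is monotone, so \eqref{Lip} holds for almost every
$a\in(-r,r)$. Fix such an $a$, and take $L\geq1$ with $|T(b)-T(a)|\leq L|b-a|$ for $b$
near $a$. Let $\tau=T(a)-t>0$ be small.

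For $a'=a+\tau/(2L)$ we have $T(a')\geq T(a)-\tau/2>t$, so $\Omega_t^{a'}$ is not empty.
By \eqref{levels}, $\PP_{\Omega_t^a}\geq r\tau/(2L)$ at some point. Hence $\Omega_t^a$
contains a ball of radius $\sqrt{r\tau/(4L)}$.

For $b=a-\tau$ we have $T(b)-t\leq(1+L)\tau$. By \eqref{levels} and \eqref{upper}, every
point of $\Omega_t^a$ is at distance at least
\[
2\rho:=\frac{r\sqrt\tau}{\sqrt{8(1+L)}}
\]
from the complement of $\Omega_t^b$. Fix an integer $m\geq32^2(1+L)^2/r^2$. It does not
depend on $t$, and $m\rho^2/32\geq(1+L)\tau$. Therefore
$\Phi_{m\rho^2/32}(\Omega_t^b)=\emptyset$. By Proposition \ref{prop.count}, any two
points of $\Omega_t^a$ are joined by a path in $\Omega_t^a$. Lemma \ref{lem.tube},
applied to $\Omega_t^b$, then gives
\[
\diam\Omega_t^a\leq8m^{3/2}\rho=C\sqrt\tau .\qedhere
\]
\end{proof}

\subsection{Star-shaped domains become convex}

We will show that the flow eventually moves inwards at every point. By the next lemma,
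this is enough.

\begin{lemma}\label{lem.convex}
Let $\Omega$ be a bounded connected open set such that $\Phi_h(\Omega)\subset\Omega$ for
all small $h>0$. Then $\Omega$ is convex.
\end{lemma}

\begin{proof}
Suppose that $\Omega$ is not convex. Since it is polygonally connected, there are points
$y_0,y_1,y_2$ such that $[y_0,y_1]\cup[y_0,y_2]\subset\Omega$ and
$[y_1,y_2]\not\subset\Omega$. These points span a plane $\Pi$. After moving $y_1$ and
$y_2$ slightly away from $y_0$ along the two sides, we may assume that the closed
triangle $\Delta$ with these vertices has a point $y\notin\Omega$ in its relative
interior.

Choose $z\in\Pi$ on the perpendicular bisector of $[y_1,y_2]$, on the side opposite to
$y_0$, so far away that $|y-z|>|y_1-z|$. Let $p$ maximize $|\cdot-z|$ over the compact
set $\Delta\setminus\Omega$. Then $p$ lies in the relative interior of $\Delta$. Put
$z'=2z-p$ and $\ell=|p-z'|$. If $q\neq p$ and $|q-z'|\geq\ell$, then $|q-z|>|p-z|$.
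Hence, for some $\rho>0$,
\[
G:=\{q\in\Pi:\ 0<|q-p|\leq2\rho,\ |q-z'|\geq\ell\}\subset\Omega .
\]
Let $u$ solve \eqref{PE} with $u_0=\dist(\cdot,\RR^N\setminus\Omega)$. The set
$G_1=G\cap\{|q-p|\geq\rho\}$ is compact, so $u>0$ on $G_1\times[0,h]$ for small $h>0$.
Fix such an $h$ with $\Phi_h(\Omega)\subset\Omega$. The set
$G_2=G\cap\{|q-z'|^2\geq\ell^2+2h\}$ is also compact. Thus there is $\alpha>0$ such that
$u\geq2\alpha$ on $(G_1\times[0,h])\cup(G_2\times\{0\})$, and $u^\eps\geq\alpha$ there
for small $\eps$.

Start the game at $(p,h)$, with $\eps=\sqrt{2h/n}<\rho$. At each position $q$, Paul
chooses $v$ parallel to $\Pi$ and orthogonal to $q-z'$. (This is the concentric strategy
of \cite{KS,Misu,GMRR}.) Whatever Carol does, $|q-z'|^2$ increases by $\eps^2$ in each
round. So either the position reaches $G_1$, or the game ends in $G_2$. By \eqref{DPP},
$u^\eps(p,h)\geq\alpha$. Letting $\eps\to0$ we get $p\in\Phi_h(\Omega)\subset\Omega$,
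which contradicts the choice of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.star}]
For $0<\lambda<1$, star-shapedness gives
\begin{equation}\label{star}
\lambda\Omega_0+B_{(1-\lambda)r}(0)\subset\Omega_0 .
\end{equation}
By \eqref{lower}, $\PP_{\Omega_0}\geq r^2(1-\lambda)$ in $\lambda\Omega_0$. Let
\[
T-\frac{r^4}{32R^2}\leq s<t<T,\qquad\lambda=\sqrt{s/t},\qquad x\in\Omega_t .
\]
Here $s>0$, because $T\geq r^2/2$ and $r\leq R$. By \eqref{basic},
$\Phi_s(\lambda\Omega_0)=\lambda\Omega_t$. Theorem \ref{thm.power} and \eqref{upper}
then give
\[
\dist(\lambda x,\RR^N\setminus\Omega_s)\geq\frac{r^2(1-\lambda)}{\sqrt{8(T-s)}}
\geq2R(1-\lambda).
\]
Since $|x-\lambda x|\leq R(1-\lambda)$, we deduce that
\begin{equation}\label{speed}
\dist(x,\RR^N\setminus\Omega_s)\geq\frac{r^2(1-\lambda)}{\sqrt{32(T-s)}}>0 .
\end{equation}
Therefore $\Omega_t\subset\Omega_s$ for all $t\in(s,T)$. The set $\Omega_s$ is connected
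by Proposition \ref{prop.count}, so it is convex by Lemma \ref{lem.convex}.

Now let $t\to T$ in \eqref{speed}. We have $x\to x_*$ by Theorem \ref{thm.point}, and
$1-\sqrt{s/T}\geq(T-s)/(2T)$. This gives $B_{c\sqrt{T-s}}(x_*)\subset\Omega_s$.

Finally, for small $b>0$, \eqref{star} implies that
\[
(1-2b/r)\,\Omega_0\subset\Omega_0^{b}\subset\Omega_0\subset\Omega_0^{-b}
\subset(1+b/r)\,\Omega_0 .
\]
By \eqref{basic}, $(1-2b/r)^2T\leq T(b)\leq T\leq T(-b)\leq(1+b/r)^2T$. Hence
\eqref{Lip} holds at $a=0$, and Theorem \ref{thm.generic} gives
$\diam\Omega_s\leq C\sqrt{T-s}$ for $s$ close to $T$. Since $x_*\in\Omega_s$, the outer
inclusion follows after enlarging $C$.
\end{proof}

\end{document}
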